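\documentclass[twocolumn,floatfix,prd,aps,tightenlines]{revtex4}
\usepackage{amsmath,amssymb,bm}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The last orbits of binary black holes with a small mass ratio:\\
a proof that the plunge waveform is universal}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study exact solutions of the vacuum Einstein equations in which a
black hole of small mass $\eps$ plunges into a subextremal Kerr black
hole, starting from a quasicircular orbit at a distance $\delta$ from
the innermost stable circular orbit. The number of orbits grows at
least as $|\delta|^{-1/2}$. We prove that the black-hole region is
disconnected on the early slices but connected in spacetime, and we
determine the mass and spin of the remnant to first order in $\eps$.
We then prove that, as $\eps\to0$, the waveform $\psi_4/\eps$ equals a
universal function, plus a second universal function with a
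coefficient of order $\delta^2$, plus an error $O(|\delta|^3)$. The
second function cannot be absorbed into the time, phase or amplitude
of the first, so the rate is optimal. This establishes, for small mass
ratios and all multipoles, the insensitivity of the plunge to the
initial separation that Campanelli, Lousto and Zlochower observed in
equal-mass simulations.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

The loudest gravitational waves from a black-hole binary come from its
last orbit and merger, and waveform models assume that this signal
does not depend on where a calculation is started. Campanelli, Lousto
and Zlochower~\cite{CLZ} tested the assumption with an equal-mass
binary that merged after one and a third orbits. They measured the
mass and spin of the remnant, and found that the plunge waveform
nearly coincided with that of a binary started at the innermost stable
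circular orbit (ISCO). They conjectured that quasicircular binaries
have a common plunge waveform, essentially independent of the initial
separation.

The evidence has grown considerably since then. Simulations confirmed
the effect over a range of separations~\cite{Baker} and have reached
175 orbits~\cite{Szilagyi}. For small mass ratios, matched asymptotic
expansions~\cite{BD,OT,Ribes} indicate that the plunge follows the
geodesic that leaves the ISCO in the infinite past. The linear
waveform of this geodesic has been computed~\cite{HK,UW,Su,Bourg},
its corrections have been organized in formal series~\cite{KCP}, and
its ringdown has been compared with that of other
plunges~\cite{Generic}. These results are numerical or formal. On the
rigorous side, Hintz~\cite{HI,HIII} constructed exact mergers of small
mass ratio, which settle down to a single black hole by the stability
of the Kerr family~\cite{KS,HKerr,Szeftel}. He conjectured that their
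black-hole region is connected~\cite{HIII}, and asked whether the
final parameters can be estimated from the orbit~\cite{HKerr}.

Here we prove that conjecture, answer that question to first order in
the mass ratio, and prove the universality of the plunge waveform of
these exact solutions with the optimal rate. The limit of small mass
ratio is taken at fixed orbit. The results therefore do not cover
equal masses or a long radiation-driven inspiral.

\section{Formulation}\label{Sec:Form}

Let $g$ be the Kerr metric with parameters $|a|<M$ and horizon radius
$r_+$. Lengths are measured in units of $M$. We use coordinates
$(t,r,\theta,\phi)$ on $r\ge M$ that are regular on the future
horizon, with $\partial_t$ and $\partial_\phi$ Killing and with
spacelike, asymptotically flat $t$ slices. We take three results from
the literature.

The first is the gluing theorem of Refs.~\cite{HI,HIII}. Let $\gamma$
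be a timelike geodesic that starts outside the horizon at $t=t_0$ and
falls into the hole, and let $(\tau,y)$ be Fermi coordinates along it.
For small $\eps$ there is a vacuum metric $g_\eps$, defined for
$t\ge t_0$ and $r\ge M$ outside the tube $|y|\le\eps$ up to any fixed
time, whose initial data are those of $g$ outside a compact set. Near
$\gamma$,
\begin{equation}\label{near}
g_\eps=g-g_{\rm flat}+\hat g_\eps+o(1)
\end{equation}
uniformly. Here $\hat g_\eps$ is the Schwarzschild metric of mass
$\eps$, with horizon at $|y|=2\eps$ and with $d\tau$ timelike. On
compact sets away from $\gamma$, with all derivatives,
\begin{equation}\label{far}
g_\eps=g+\eps h+o(\eps),\qquad \delta G[h]=8\pi T_\gamma,
\end{equation}
where $\delta G$ is the linearized Einstein operator and $T_\gamma$ is
the stress tensor of a unit point mass. The field $h$ is conormal to
$\gamma$: it is smooth elsewhere, and derivatives along vector fields
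tangent to $\gamma$ do not worsen its singularity.

The smooth part of $h$ enters the construction as an unspecified
solution of a linear equation~\cite{HI,HLin}. Up to gauge, one may
therefore add to $h$ any smooth homogeneous solution with compactly
supported data. We use this freedom once, at the end of
Sec.~\ref{Sec:Config}.

The second result is Kerr stability~\cite{KS,HKerr,Szeftel}. After the
small hole has crossed $r=M$, the data differ from Kerr by $O(\eps)$
on a compact set. The solution then exists for all later times, stays
uniformly close to $g$, and tends to a Kerr metric $g_f$ whose mass
and angular momentum $(M_f,J_f)$ differ from $(M,aM)$ by
$O(\eps^{1/2})$. We need only the following weak form of the decay
estimates in Refs.~\cite{KS,Szeftel}. On a fixed shell of large radius
there are coordinates in which, at late times,
\begin{equation}\label{stab}
|g_\eps-g_f|\le C\eps^{1/2}t^{-1-\sigma},
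\end{equation}
with $0<\sigma<1$, and likewise for the first several derivatives.

The third result concerns the linearized Weyl scalar $\psi_4[h]$,
taken in a principal tetrad that is regular on the horizon. It is
invariant under infinitesimal changes of gauge and tetrad. Hence
Eq.~(\ref{far}) gives $\psi_4[g_\eps]/\eps\to\psi_4[h]$ away from
$\gamma$, for any null tetrad of $g_\eps$ within $O(\eps)$ of the
principal one. It obeys the Teukolsky equation~\cite{Teuk,Wald}
\begin{equation}\label{teuk}
{\cal T}\psi_4[h]={\cal S}(T_\gamma).
\end{equation}
Both operators are stationary and axisymmetric. The operator $\cal T$
has principal part $\Box_g$ and analytic coefficients. The principal
part of ${\cal S}(T)$ is a nonzero multiple of
$F^{ab}F^{cd}\nabla_a\nabla_cT_{bd}$, with $F=n\wedge\bar m$.

Millet~\cite{Millet} proved that homogeneous solutions with smooth,
compactly supported data at $t=0$ are $O(t^{-7})$ at bounded $r$.
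Their $t$ and $\phi$ derivatives are solutions of the same kind, and
elliptic estimates then bound the remaining derivatives in $r>r_+$. By
the uniform boundedness principle, for data supported in a fixed
compact set, for each $k$, and for each compact range of $r>r_+$,
there are $C$ and $j$ such that
\begin{equation}\label{price}
\sum_{|\alpha|\le k}|\partial^\alpha\psi|\le
C(1+t)^{-7}\|{\rm data}\|_{H^j}.
\end{equation}

To apply this bound to a point mass we cut the worldline into short
pieces. Let $z=(x^\mu,u^\mu)$ be a point together with a future
timelike vector, and let $\gamma_z$ be the affinely parametrized
geodesic that it determines. Fix a smooth function $\rho$ with unit
integral and small support, and set
\begin{equation}\label{piece}
T_z^{ab}=r(z)^2\int\rho(\tau)\,\dot\gamma_z^a\dot\gamma_z^b\,
\delta_4(x,\gamma_z(\tau))\,d\tau .
\end{equation}
If $z(s)$ is the position and four-velocity of $\gamma$, with
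$ds=-d\tau/r^2$, then $T_\gamma=\int T_{z(s)}ds$ away from the ends of
the range of integration. Let $G(x;z)$ be the retarded solution of
${\cal T}G={\cal S}(T_z)$.

Covectors normal to a timelike curve are spacelike, so $\cal T$ is
elliptic on them. The symbol calculus~\cite[Sec.~18.2]{Hormander}
gives a conormal solution modulo a smooth, compactly supported error.
It is singular only on the piece of worldline and depends smoothly on
$z$. Removing the error changes it by a smooth function of $(x,z)$.
Thus $G$ is smooth when $x$ is off the piece. Once the piece has
ended, $G$ and its $z$ derivatives are homogeneous solutions with
smooth, compactly supported data. Equation~(\ref{price}) yields
\begin{equation}\label{kernel}
|\partial_{x,z}^\alpha G(x;z)|\le C_\alpha
\bigl(1+|t(x)-t(z)|\bigr)^{-7}.
\end{equation}
This holds when $z$ ranges over a compact set modulo translations in
$t$ and $\phi$, $r(x)$ ranges over a compact subset of $(r_+,\infty)$,
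and $x$ stays a fixed distance away from the piece.

\section{Initial Configuration}\label{Sec:Config}

Let $r_I$, $E_I$, $L_I$ and $\Omega_I$ be the radius, specific energy,
specific angular momentum and frequency of the prograde or retrograde
ISCO. Fix $K>0$. We call an equatorial geodesic a {\it quasicircular
plunge} if it falls into the hole and its initial values satisfy
\begin{equation}\label{qc}
r=r_I+\delta,\quad
\Bigl|\frac{dr}{d\tau}\Bigr|\le K|\delta|^{3/2},\quad
|\Delta L|\le K\delta^2,
\end{equation}
where $\Delta L=L-L_I$ and $\delta\neq0$ is small. The angular
momentum of circular orbits is stationary at the ISCO, so the last
condition says that $L$ is within $O(\delta^2)$ of its circular value.
We align different plunges by setting $t=\phi=0$ at the horizon
crossing. The constants in this section depend on $a$ and $K$, but not
on the plunge.

With $w=1/r$, the radial equation is $(dw/ds)^2=P(w)$,
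where~\cite{Chandra}
\begin{eqnarray}
P&=&E^2-1+2Mw-[L^2-a^2(E^2-1)]w^2+Aw^3,\nonumber\\
A&=&2M(L-aE)^2.
\end{eqnarray}
At the ISCO values $P=A(w-w_I)^3$ with $A>0$. There we also have
$\partial_EP=2g^{rr}u^t\ne0$ and $\partial_LP=-2g^{rr}u^\phi$.
Evaluating the radial equation at the initial point therefore gives
\begin{equation}\label{energy}
E=E_I+\Omega_I\Delta L+O(|\delta|^3).
\end{equation}

All roots of $P$ lie near $w_I$, so on a plunge the solution of the
radial equation reaches $w=\infty$. We put $s=0$ there, so that $s$
increases toward the past. Then
\begin{equation}\label{wp}
w=w_c+\frac4A\,\wp(s),\qquad \wp'^2=4\wp^3-p\wp-q,
\end{equation}
where $\wp$ is the Weierstrass function. The quantities $w_c$, $p$ and
$q$ are smooth in $(E,L)$ and equal $w_I$, $0$ and $0$ at the ISCO. At
the starting point $s=s_0$, Eq.~(\ref{qc}) gives $\wp=O(\delta)$ and
$\wp'=O(|\delta|^{3/2})$. Hence, for a constant $p_1$,
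\begin{equation}\label{pq}
p=p_1\Delta L+O(|\delta|^3),\qquad q=O(|\delta|^3).
\end{equation}

By homogeneity, $s^2\wp$ is an analytic function of $(ps^4,qs^6)$ near
the origin. Set $s_\delta=c|\delta|^{-1/2}$ with $c$ small. For $s$
bounded away from zero and $s\le s_\delta$,
\begin{equation}\label{laurent}
\wp=s^{-2}+\tfrac1{20}\,p_1\Delta L\,s^2+O(|\delta|^3s^4),
\end{equation}
and this expansion can be differentiated in $s$. For
$0<s\le s_\delta$ we have $\wp\ge|\delta|/(2c^2)$, which exceeds
$\wp(s_0)$ if $c$ is small enough. It follows that $s_0>s_\delta$. On
$[s_\delta,s_0]$ the function $\wp$ is convex and bounded below by a
root of the cubic in Eq.~(\ref{wp}), so $r=r_I+O(\delta)$ there. The
same is true up to $s_0+1$ if we prolong the geodesic to the past.

Let $\gamma_*$, with state $z_*(s)$, be the geodesic with $E=E_I$,
$L=L_I$ and $\wp=s^{-2}$. Let $Z(s)$ be the derivative at $\Delta L=0$
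of the aligned family~(\ref{wp}) with $E=E_I+\Omega_I\Delta L$. Fix
$s_1>0$ such that $\gamma_*(s_1)$ lies in $M<r<r_+$. Then
\begin{equation}\label{orbit}
z(s)=z_*(s)+\Delta L\,Z(s)+O(|\delta|^3s^5),\quad Z=O(s^3),
\end{equation}
for $s_1\le s\le s_\delta$.

On a bounded range of $s$, Eq.~(\ref{orbit}) follows from
Eq.~(\ref{energy}) and smooth dependence on $(E,L)$. For larger $s$,
the quantities $r$, $u^\mu$, $dt/ds$ and $d\phi/ds$ are smooth
functions of $(w,w',E,L)$. By Eq.~(\ref{laurent}), each differs from
its value on $\gamma_*$ by a term $\Delta L\,O(s^2)$ that is linear in
$\Delta L$, plus $O(|\delta|^3s^4)$. One integration gives $t$ and
$\phi$, and proves the claim.

Both $|dt/ds|$ and $|d\phi/ds|$ are bounded below near the ISCO. Thus
$|t|$ is comparable to $s$ for large $s$, and the number of orbits
obeys
\begin{equation}\label{N}
N\ge c'|\delta|^{-1/2},\qquad c'>0.
\end{equation}

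Quasicircular plunges exist for both signs of $\delta$. Take
$dr/d\tau=0$ and $\Delta L=\pm\kappa\delta^2$ with $\kappa>0$ small.
The initial value $\wp_0$ is comparable to $\delta$ in size, and the
cubic is
\[
(\wp-\wp_0)\,[(2\wp+\wp_0)^2+3\wp_0^2-p].
\]
Since $|p|\le\wp_0^2$ for small $\kappa$ and $\delta$, the second
factor is positive and the orbit plunges. Rescaling $\wp$ by $|\wp_0|$
shows that $N$ is comparable to $|\delta|^{-1/2}$ for these data.

It remains to specify the initial radiation. Outside the horizon and
for $t\ge t_0$ we write
\begin{equation}\label{split}
\psi_4[h]=\int_{s_1}^{s_0+1}G(\,\cdot\,;z(s))\,ds+\psi_{\rm sp},
\end{equation}
taking the support of $\rho$ so small that the omitted pieces lie
inside the horizon. The spurious part $\psi_{\rm sp}$ solves the
homogeneous equation in this region and near the whole initial slice.
It is smooth off $\gamma$, and hence also on $\gamma$, because a
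singularity would propagate away along a null geodesic. Its initial
data are supported in some ball $r\le R_0$. We denote their $H^j$ norm
by $W$.

The solutions can be chosen so that $R_0$ and $W$ are bounded
independently of the plunge. To see this, note that the initial states
lie in a compact set modulo symmetries. As in Sec.~\ref{Sec:Form},
solve the Lorenz-gauge wave equation with source $T_\gamma$, modulo
smooth terms, by a conormal field $h^s$ that is supported near
$\gamma$ and depends smoothly on the initial state. Since $T_\gamma$
is conserved, the gauge condition of $h^s$ obeys a wave equation with
a smooth source. It is conormal, so it is smooth. Therefore
$f=8\pi T_\gamma-\delta G[h^s]$ is smooth and conserved.

The only obstruction to solving $\delta G[h^r]=f$ with compactly
supported data is the set of Killing charges of $f$~\cite{HLin}. We
cancel them with a combination of fixed sources placed in $r<M$, which
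cannot influence our domain. The linearized constraints are then
solved by a continuous linear operator with fixed support~\cite{CD}.
Hence $h^0=h^s+h^r$ has bounded $R_0$ and $W$.

Finally, let $h$ be the field supplied by the gluing theorem. A
conormal gauge transformation puts the homogeneous solution $h^0-h$ in
Lorenz gauge modulo smooth terms, and it is then smooth by
ellipticity. Adding this smooth solution to $h$ gives a first-order
field with the same $\psi_4$ as $h^0$.

\section{Results}\label{Sec:results}

We begin with the horizons and the remnant. These two results hold for
every timelike geodesic that falls into the hole, quasicircular or
not. Let $\cal B$ be the black-hole region of $g_\eps$, that is, the
set of points from which no causal curve escapes to infinity.

\medskip\noindent
{\it (A) Let $t_1$ be any time before $\gamma$ crosses the horizon.
For small $\eps$, the two holes lie in different components of
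${\cal B}\cap\{t={\rm const}\}$ for all $t_0\le t\le t_1$. The set
$\cal B$ itself is connected.}
\medskip

Fix $M<r_1<r_2<r_+$, and let $\cal I$ be the union of $\{r\le r_1\}$
and the tube $\{|y|\le3\eps/2\}$. This set is connected. We first show
that ${\cal I}\subset{\cal B}$. By Eq.~(\ref{near}) the boundary of
the tube is spacelike, and future causal curves cross it only inward.

For the other part, write $r=r(\tau,0)+\tilde r$ near $\gamma$, with
$\tilde r=O(|y|)$. Define $f=r(\tau,0)+\chi\tilde r$ there, and $f=r$
elsewhere. Here $\chi$ is a fixed cutoff function of $\ln|y|/\ln\eps$
that vanishes for $|y|\le\eps^{2/3}$ and equals one for
$|y|\ge\eps^{1/3}$. Then $f-r\to0$ and
\begin{equation}
df=(1-\chi)\,\dot r\,d\tau+\chi\,dr+O(1/|\ln\eps|).
\end{equation}
In $r_1\le r\le r_2$ the covectors $\dot r\,d\tau$ and $dr$ are
timelike for $g$ and have the same orientation. Where
$|y|\ge\eps^{2/3}$ we have $g_\eps-g\to0$, and elsewhere $df$ is a
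multiple of $d\tau$. Thus $df$ is timelike for $g_\eps$ in this range
of $r$, and $f$ decreases to the future. No causal curve can pass from
$r_1$ to $r_2$, so ${\cal I}\subset{\cal B}$.

Next, every point can be joined to $\cal I$ by a future timelike
curve. The metric $g$ has a uniformly timelike stationary vector field
along which $r$ decreases at a definite rate, obtained by tilting the
ingoing principal null direction. Follow this field until the curve
reaches $r_1$ or comes within a small fixed distance of $\gamma$. In
the second case, switch to the corresponding field of $\hat g_\eps$.
Both are timelike for $g_\eps$ where they are used, by
Eq.~(\ref{near}) and stability. A future curve that starts in $\cal B$
stays in $\cal B$, so $\cal B$ is connected.

Last, surround $\gamma$ by a small sphere of fixed radius on each
slice $t_0\le t\le t_1$. These spheres form a compact subset of the
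Kerr exterior. From each of its points there is a uniformly timelike
curve of $g$ that escapes to infinity, and a small deformation makes
it miss $\gamma$. By compactness, these curves can be chosen to remain
timelike for $g_\eps$ for all small $\eps$. The spheres therefore lie
outside $\cal B$ and separate the holes. This proves (A).

To measure masses and spins we use the linearized charges
$Q[k]$~\cite{AD,DB}. For each Killing field $\xi$ of $g$, the charge
is the integral over a sphere of a two-form that is linear in $k$ and
$\nabla k$, and whose exterior derivative is dual to
$\delta G[k]_{ab}\xi^b/8\pi$. The charges vanish on pure gauge fields.
On a variation of the Kerr family they equal the variations of the
mass and the angular momentum (a vector if $a=0$). We define the
initial parameters of the large hole by
$(M_1,J_1)=(M,aM)+Q[g_\eps-g]$, using a sphere on the initial slice
that encloses that hole alone.

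\medskip\noindent
{\it (B) The mass and angular momentum of the remnant are}
\begin{equation}\label{remnant}
M_f=M_1+\eps E+o(\eps),\quad J_f=J_1+\eps L+o(\eps).
\end{equation}

The data for $h$ vanish at large $r$. By the Stokes theorem, $Q[h]=0$
at all times on spheres outside the orbit, and $Q[h]=-(E,L)$ on the
inner sphere. We must therefore show that $b=(M_f-M,\,J_f-aM)$ is
$o(\eps)$. Stability alone gives a weaker bound, and it uses different
coordinates from Eq.~(\ref{far}).

We first compare charges in two coordinate systems. Suppose that
$\Phi^*(g+k_1)=g+k_2$ on a piece of the shell of unit duration, and
that $k_1$, $k_2$ and their first few derivatives are bounded by a
small number $\eta$. Then
\begin{equation}\label{rigid}
|Q[k_2]|\le C|Q[k_1]|+C\eta^2 .
\end{equation}
Indeed, the second derivatives of $\Phi$ are fixed by the Christoffel
symbols, so by compactness $\Phi$ is close to an isometry of Kerr.
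After composing with the nearest isometry, $\Phi$ is a displacement by
a small vector field $\xi$ orthogonal to the Killing fields. Korn's
inequality gives $\xi=O(\eta)$. Hence
$k_2=k_1+{\cal L}_\xi g+O(\eta^2)$, which implies Eq.~(\ref{rigid}).
By stationarity, $C$ does not depend on time.

In the coordinates of Eq.~(\ref{stab}), write $g_\eps=g+\beta+k$ with
$\beta=g_f-g$. Then $Q[\beta]=b+O(|b|^2)$. Subtracting the Einstein
equations for $g_f$ from those for $g_\eps$, we find
\begin{equation}
|\delta G[k]|\le C(|\beta|_{C^2}+|k|_{C^2})|k|_{C^2}
\le C\eps\,t^{-1-\sigma}.
\end{equation}
Since $Q[k]\to0$ as $t\to\infty$, integration in time gives
$|Q[k]|\le C\eps T^{-\sigma}$ at any late time $T$.

Now fix $T$. The corresponding piece of the shell stays in a compact
set as $\eps\to0$. By smooth dependence on the Cauchy data,
Eq.~(\ref{far}) extends to that set. We apply Eq.~(\ref{rigid}) with
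$k_1=\eps h+o(\eps)$ and $k_2=\beta+k$. For small $\eps$ we may take
$\eta=C(|b|+\eps^{1/2}/T)$. Since $Q[h]=0$,
\begin{equation}
|b|\le C|b|^2+C\eps T^{-\sigma}+o(\eps).
\end{equation}
The first term on the right can be absorbed, because $b\to0$. Thus
$\limsup|b|/\eps\le CT^{-\sigma}$ for every $T$, which proves (B).

For a quasicircular plunge with $a=0$, Eq.~(\ref{remnant}) says that
the large hole gains the mass $\sqrt{8/9}\,\eps$ and the angular
momentum $\sqrt{12}\,M\eps$, up to relative errors $O(\delta^2)+o(1)$.

We now turn to the waveform. Define
\begin{eqnarray}
\Psi(x)&=&\int_{s_1}^\infty G(x;z_*(s))\,ds,\label{Psi}\\
\Psi_1(x)&=&\int_{s_1}^\infty
Z(s)\cdot\partial_zG(x;z_*(s))\,ds.\label{Psi1}
\end{eqnarray}
By Eqs.~(\ref{kernel}) and (\ref{orbit}), the integrands and their $x$
derivatives are $O(s^{-7})$ and $O(s^{-4})$, so both integrals
converge. They depend only on $M$, $a$ and the sense of the orbit. The
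first is the retarded field of $\gamma_*$.

\medskip\noindent
{\it (C) Let $\cal O$ be a compact subset of the spacetime region
$r>r_I$, and let $k\ge0$. For every quasicircular plunge with $\delta$
small enough,}
\begin{eqnarray}
&&\lim_{\eps\to0}\Bigl\|\frac{\psi_4[g_\eps]}{\eps}-\Psi
-\Delta L\,\Psi_1\Bigr\|_{C^k({\cal O})}\nonumber\\
&&\qquad\qquad\le C\bigl(|\delta|^3+W|\delta|^{7/2}\bigr),\label{main}
\end{eqnarray}
{\it where $C$, and the order $j$ of the norm $W$, depend only on $a$,
$K$, $R_0$, $k$ and $\cal O$.}
\medskip

The set $\cal O$ can be an extraction sphere, such as $r=20M$,
followed through the plunge and through any finite stretch of the
ringdown. The bound then applies to each $(\ell,m)$ mode and to their
sum.

For the proof we may replace $\psi_4[g_\eps]/\eps$ by $\psi_4[h]$ and
use Eq.~(\ref{split}). The initial slice precedes $\cal O$ by a time
at least of order $s_\delta$. Equation~(\ref{price}) then gives
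$\psi_{\rm sp}=O(Ws_\delta^{-7})=O(W|\delta|^{7/2})$.

For $s\ge s_\delta$, both $\gamma$ and $\gamma_*$ remain near the
ISCO. By Eq.~(\ref{kernel}), this range contributes
$O(s_\delta^{-6})=O(|\delta|^3)$ to Eqs.~(\ref{split}) and
(\ref{Psi}), however long the binary has been orbiting. It contributes
$O(\delta^2s_\delta^{-3})=O(|\delta|^{7/2})$ to $\Delta L\,\Psi_1$.

For $s_1\le s\le s_\delta$, Eq.~(\ref{orbit}) gives
$|z-z_*|\le C\delta^2s^3\le C|\delta|^{1/2}$. Hence Eq.~(\ref{kernel})
applies on the segment between $z_*$ and $z$, and Taylor's theorem
gives
\begin{eqnarray}
&&|G(x;z)-G(x;z_*)-\Delta L\,Z\cdot\partial_zG(x;z_*)|\nonumber\\
&&\quad\le Cs^{-7}(|\delta|^3s^5+\delta^4s^6)\le C|\delta|^3s^{-2}.
\end{eqnarray}
The integral of the right side is $O(|\delta|^3)$. The same bounds
hold for the $x$ derivatives, and this proves (C).

For the solutions with bounded $W$ found in Sec.~\ref{Sec:Config}, the
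limiting waveforms of two binaries started at $r_I+\delta$ and
$r_I+\delta'$ differ by $O(\delta^2+\delta'^2)$. Letting $\delta\to0$,
and $\eps\to0$ sufficiently fast, we obtain a sequence of exact
mergers for which $N\to\infty$ and $\psi_4/\eps\to\Psi$. The next
statement shows that the rate cannot be improved, even by small
adjustments of the amplitude, time and phase.

\medskip\noindent
{\it (D) Let $r_I<r_a<r_b$. On the region $r_a<r<r_b$, the function
$\Psi_1$ is not a linear combination of $\Psi$, $\partial_t\Psi$ and
$\partial_\phi\Psi$.}
\medskip

Suppose that
$U=\Psi_1+c_0\Psi+c_1\partial_t\Psi+c_2\partial_\phi\Psi$ vanishes
there, for some complex constants $c_i$. Off $\gamma_*$ we have
${\cal T}U=0$. Let $r_*(t)$ be the radius of $\gamma_*$. Given a small
$\kappa>0$, choose a smooth function $\varrho(t)\ge r_*(t)$ that
equals $r_*(t)$ at early times and satisfies
$r_I-\kappa\le\varrho\le r_I$ and $|\varrho'|\le\kappa$.

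We claim that $U=0$ on $\varrho(t)<r<r_b$. Otherwise the support of
$U$ contains a point of this region, at some time $t_2$. The function
\[
H=r-\varrho(t)-\kappa\bigl(\sqrt{1+(t-t_2)^2}-1\bigr)
\]
then attains a positive maximum on the part of the support in
$\varrho\le r\le r_a$. The maximum is off $\gamma_*$, and near it $U$
vanishes on one side of a level surface of $H$. This surface is not
characteristic, because $dH=dr+O(\kappa)dt$ and $g^{rr}>0$. Holmgren's
theorem~\cite[Thm.~8.6.5]{Hormander} says that $U$ vanishes near the
maximum, which is a contradiction.

So, at early times, $U$ vanishes on one side of a hypersurface that
contains $\gamma_*$. Let $Y$ be the part normal to $\gamma_*$ of the
displacement $Z^\mu\partial_\mu-c_1\partial_t-c_2\partial_\phi$. The
real part of this displacement changes $L$, which a displacement along
the worldline cannot do. Hence $Y\ne0$ at some early point.

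In Fermi coordinates there, the most singular part of the stress
tensor that sources $U$ is $-u^au^b\,Y\cdot\partial_y\delta_3(y)$. By
Eq.~(\ref{teuk}), the most singular part of $U$ is a nonzero multiple
of
\begin{equation}
\Pi(\partial_y)\frac1{|y|},\qquad
\Pi(\xi)=(Y\cdot\xi)\,(F^{ab}\xi_au_b)^2 .
\end{equation}
This function is homogeneous, so it must vanish on a half-space. It is
analytic, so it vanishes for all $y\ne0$. Its Fourier transform, a
multiple of $\Pi(\xi)/|\xi|^2$, is then a polynomial. But
$F^{ab}u_b\ne0$, because $n\cdot u\neq0$, so $\Pi$ is a product of
three nonzero linear forms. The quadratic form $|\xi|^2$ in three
variables is irreducible over $\mathbb C$ and cannot divide such a
product. This proves (D).

Only finitely many constants $c_i$ are involved, so (D) also holds on
a sufficiently large compact subset of the region. For the data with
$\Delta L=\pm\kappa\delta^2$, the deviation from $\Psi$ on this set is
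of exact order $\delta^2$, or $N^{-4}$. Table~\ref{table:results}
collects the contributions.

\begin{table}
\caption{Contributions to $\lim\psi_4/\eps$ during the plunge, for
bounded $W$. The last column refers to the data of
Sec.~\ref{Sec:Config} with zero radial velocity. The first two orders
are exact for these data, and the last two are upper bounds.}
\label{table:results}
\begin{ruledtabular}
\begin{tabular}{lll}
Contribution & Order in $\delta$ & Order in $N$\\
\hline
Universal waveform $\Psi$ & $1$ & $1$\\
Correction $\Delta L\,\Psi_1$ & $\delta^2$ & $N^{-4}$\\
Remaining orbital history & $|\delta|^3$ & $N^{-6}$\\
Spurious initial radiation & $|\delta|^{7/2}$ & $N^{-7}$\\
\end{tabular}
\end{ruledtabular}
\end{table}

\section{Discussion}\label{Sec:Dis}

We have obtained counterparts, for exact solutions with arbitrarily
many orbits and any subextremal spin of the large hole, of the three
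findings of Ref.~\cite{CLZ}. Two black holes become one, the mass and
spin of the remnant are determined, and the plunge waveform loses its
memory of the initial separation. The leading memory is carried by the
single number $\Delta L$, and the spurious radiation in the initial
data enters at higher order.

The existence of the spacetimes is due to Hintz~\cite{HI,HIII,HKerr}.
Statement (A) proves his conjecture about their black-hole region, and
(B) answers his question about the final parameters at first order.
The rule~(\ref{remnant}) has long been used in
astrophysics~\cite{HB}. Our contribution is to show that it survives
the infinite nonlinear evolution after the merger. Likewise, $\Psi$ is
the function computed in Refs.~\cite{HK,Su,Bourg}, and corrections due
to offsets in $E$ and $L$ appear in the formal expansions of
Ref.~\cite{KCP}. To our knowledge, the error bound~(\ref{main}), its
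validity for exact solutions, and the proof of optimality are new. All
of our results rest on the gluing, stability and decay theorems quoted
in Sec.~\ref{Sec:Form}, several of which are recent preprints.

We have not proved the conjecture of Ref.~\cite{CLZ} for comparable
masses. We also have no explicit bound on how small $\eps$ must be for
a given $\delta$, and the waveform is controlled only at finite
radius. In our limit radiation reaction is negligible during the $N$
orbits, so the initial separation has to lie near the ISCO. For a
binary that arrives there by a slow inspiral, the formal analyses of
Refs.~\cite{BD,OT} give $\Delta L\propto\eps^{4/5}$.
Equation~(\ref{main}) suggests that its waveform differs from $\Psi$
by a multiple of $\eps^{4/5}\Psi_1$, whatever the initial separation.
A proof would require exact solutions on the radiation-reaction time
scale, which the present gluing theorems do not provide.

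\end{document}
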